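\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{con}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bR}{{\mathbb{R}}}
\newcommand{\bQ}{{\mathbb{Q}}}
\newcommand{\one}{{\mathbf{1}}}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Vertex Splitting Preserves Global Rigidity]{Vertex Splitting Preserves Global Rigidity in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Vertex splitting preserves the generic rigidity of graphs in $\bR^d$. We prove Whiteley's conjecture that it also preserves generic global rigidity, for every $d$, provided both new vertices have degree at least $d+1$. We also determine exactly when the variant without a bridging edge preserves global rigidity. The main step is a gap theorem: the stress matrices of a generic framework of a $(d+1)$-connected graph never have a common kernel of dimension $d+2$. In addition we show that the stress forces at a vertex of a generic globally rigid framework satisfy no algebraic relation other than equilibrium.
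\end{abstract}
\maketitle

\section{Introduction}
\label{intro}

This paper shows that vertex splitting is an inductive move for global rigidity in all dimensions. Graphs are finite and simple, and $d\geq 1$ is fixed.

\begin{defn}[Whiteley \cite{Whi90}, \cite{Whi96}]\label{splitdef}
Let $v$ be a vertex of $G$ and partition its set of neighbours $N(v)$ into three possibly empty sets $C,A_1,A_2$. Replace $v$ by two vertices $v_1,v_2$ and join $v_i$ to every vertex of $C\cup A_i$. If $|C|=d-1$ and the {\rm bridging edge} $v_1v_2$ is also added, the move is a {\rm vertex split}. If $|C|=d$ and no bridging edge is added, it is a {\rm spider split}. A vertex split is {\rm non-trivial} if $A_1$ and $A_2$ are non-empty, that is, if $v_1$ and $v_2$ have degree at least $d+1$.
\end{defn}

For $d=2$ the vertex split is the edge-to-$K_3$ move, which Nixon and Owen \cite{NO} use to construct the simple $(2,1)$-tight and $(2,2)$-tight graphs. In their closing section they single out its $d$-dimensional form as one of the few moves available in every dimension, and they name global rigidity as the deeper problem for inductive methods. We are concerned with the question that joins these two themes.

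A \emph{framework} $(G,p)$ assigns a point $p_i\in\bR^d$ to each vertex $i$. It is \emph{generic} if its coordinates are algebraically independent over $\bQ$. It is \emph{globally rigid} if every framework $(G,q)$ in $\bR^d$ with the same edge lengths is congruent to it. Generic global rigidity is governed by stress matrices, whose definition is recalled in Section \ref{stresses}.

\begin{thm}[Connelly \cite{Con05}, Gortler, Healy and Thurston \cite{GHT}]\label{ght}
For a generic framework $(G,p)$ in $\bR^d$ with $n\geq d+2$ vertices the following are equivalent:
\begin{enumerate}
\item $(G,p)$ is globally rigid,
\item $(G,p)$ has a stress matrix of rank $n-d-1$,
\item the common kernel of all the stress matrices of $(G,p)$ has dimension $d+1$.
\end{enumerate}
\end{thm}

Condition (3) is treated in \cite[Section 4]{GHT}. The dimension of the common kernel is the same for all generic $p$, and we denote it by $k(G)$. In particular it makes sense to call the graph $G$ \emph{globally rigid}. Hendrickson \cite{Hen} showed that such a graph, if it has at least $d+2$ vertices, is $(d+1)$-connected and remains rigid when any edge is deleted. Jackson and Jord\'an \cite{JJ} proved the converse for $d=2$ by an inductive construction. The converse is false for $d\geq3$ \cite{Con91}, which makes moves preserving global rigidity especially valuable there.

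Whiteley proved that both splits preserve generic rigidity. The global counterpart dates from 2005; see \cite{ChW}, \cite{CW}, \cite{NR} and \cite{JT}.

\begin{con}[Whiteley]\label{wcon}
If $G$ is globally rigid in $\bR^d$ and has at least $d+2$ vertices, then every non-trivial vertex split of $G$ is globally rigid in $\bR^d$.
\end{con}

The case $d=1$ is elementary and the case $d=2$ is due to Jord\'an and Szabadka \cite{JS}. Results in higher dimensions have needed an extra hypothesis. Connelly \cite{Con09} isolated the role of the bridging edge. Jord\'an and Tanigawa \cite{JT} proved the conclusion when $G$ has a stress of maximum rank which is \emph{nondegenerate}. Cruickshank, Jackson and Tanigawa \cite{CJT1} proved it when the split graph has an infinitesimally rigid framework in which $v_1$ and $v_2$ coincide. Verifying such hypotheses is a substantial part of the work on braced triangulations and triangulated manifolds in \cite{JT}, \cite{CJT1} and \cite{CJT2}.

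Our main theorem needs no extra hypothesis and covers both moves.

\begin{thm}\label{main}
Let $G$ be globally rigid in $\bR^d$ with at least $d+2$ vertices, and let $G'$ be formed from $G$ by a vertex split or a spider split. The following are equivalent:
\begin{enumerate}
\item $G'$ is globally rigid in $\bR^d$,
\item $G'$ is $(d+1)$-connected,
\item $G'$ remains connected when $C$ and the bridging edge (if any) are deleted.
\end{enumerate}
For a vertex split these conditions hold exactly when the split is non-trivial. Thus Conjecture \ref{wcon} is true for every $d$.
\end{thm}

The obstacle is a loss of one dimension. Letting $v_1$ and $v_2$ approach each other gives $k(G')\leq d+2$, while Theorem \ref{ght} asks for $d+1$. We show that connectivity alone makes up the difference, for every graph.

\begin{thm}\label{gap}
For a $(d+1)$-connected graph $G$ with $n$ vertices the following are equivalent:
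\begin{enumerate}
\item $G$ is globally rigid in $\bR^d$,
\item some infinitesimally rigid framework $(G,p)$ in $\bR^d$ has a stress matrix of rank at least $n-d-2$,
\item $k(G)\leq d+2$.
\end{enumerate}
\end{thm}

This is sharp for all $d\geq3$. The graph of the octahedron is $4$-connected and its generic frameworks in $\bR^3$ have no non-zero stress, so $k=6=d+3$. Repeated coning gives examples in higher dimensions.

A separate argument shows that the hypotheses used in \cite{JT} and \cite{CJT1} are always satisfied. Given a stress $\omega$ and a vertex $v$, call $f_j=\omega_{vj}(p_j-p_v)$, $j\in N(v)$, the \emph{forces} at $v$. Their sum is zero.

\begin{thm}\label{forces}
Let $(G,p)$ be a generic globally rigid framework in $\bR^d$ with $n\geq d+2$ vertices.
\begin{enumerate}
\item Fix a vertex $v$. If a polynomial with rational coefficients vanishes on the forces at $v$ of every stress of $(G,p)$, then it vanishes on every system of vectors $(f_j)_{j\in N(v)}$ with sum zero.
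\item $(G,p)$ has a stress, with matrix of rank $n-d-1$, which is nondegenerate in the following sense. For every vertex $v$ and every partition of $N(v)$ into non-empty sets $X_0,\dots,X_d$, the vectors $\sum_{j\in X_i}f_j$, $1\leq i\leq d$, are linearly independent.
\item If $G'$ is a non-trivial vertex split of $G$ at $v$, then placing both $v_1$ and $v_2$ at $p_v$ gives an infinitesimally rigid framework of $G'-v_1v_2$.
\end{enumerate}
\end{thm}

Section \ref{stresses} fixes notation and deals with the connectivity statements in Theorem \ref{main}. Section \ref{theory} contains the rest of the proofs. Its central step is Lemma \ref{factor}, where we show that $k(G)=d+2$ forces a quadratic relation on the edges and that this relation must factorise. The two factors then reveal a separating set of at most $d$ vertices. Section \ref{further} lists some remaining questions.

\section{Stresses and Split Graphs}
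\label{stresses}

Let $G=(V,E)$ have $n\geq d+1$ vertices. For $x,y\in\bR^V$ define $x*y\in\bR^E$ by
\[ (x*y)_{ij}=(x_i-x_j)(y_i-y_j). \]
This product is symmetric and bilinear, and $\one*y=0$ for the all-ones vector $\one$. We identify a placement $p$ with the list $(p^1,\dots,p^d)$ of its coordinate functions $p^a\in\bR^V$. The \emph{rigidity matrix} $R_p$ is the matrix of the map $(\bR^V)^d\to\bR^E$ given by
\[ R_p(u)=\sum_{a=1}^d p^a*u^a, \qquad\text{so that}\qquad R_p(u)_{ij}=(p_i-p_j)\cdot(u_i-u_j). \]
Its rank is at most $dn-\binom{d+1}{2}$, and $(G,p)$ is \emph{infinitesimally rigid} when equality holds. A generic globally rigid framework is infinitesimally rigid \cite{AR}.

Write $I(p)$ for the image of $R_p$. A \emph{stress} is a vector $\omega\in I(p)^\perp$. Equivalently, $\sum_{j\in N(i)}\omega_{ij}(p_j-p_i)=0$ at every vertex $i$. The \emph{stress matrix} of $\omega$ is the symmetric matrix $\Omega$ with $x^T\Omega y=\omega\cdot(x*y)$. Its rows sum to zero, and its off-diagonal entries are $-\omega_{ij}$ on edges and $0$ elsewhere. The common kernel of the stress matrices is therefore
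\begin{equation}\label{kernel}
K(p)=\{x\in\bR^V : x*y\in I(p)\text{ for all }y\in\bR^V\}.
\end{equation}
It contains $\one,p^1,\dots,p^d$. Let $L(p)$ be the span of the products $x*y$ with $x,y\in K(p)$, so that $L(p)\subseteq I(p)$.

We will differentiate these objects, using the following standard facts.

\begin{lem}\label{smooth}
A generic placement $p$ has an open neighbourhood $U$ with the following properties.
\begin{enumerate}
\item For $q\in U$ the spaces $I(q)^\perp$ and $K(q)$ have constant dimension. They have bases whose entries are rational functions of $q$, with rational coefficients, defined throughout $U$.
\item Suppose $b(q)\in I(q)$ depends smoothly on $q\in U$ and $R_{q_0}(u_0)=b(q_0)$. Then there is a smooth $u(q)$ with $R_q(u(q))=b(q)$ and $u(q_0)=u_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider a matrix of rational functions with rational coefficients. A minor which vanishes at $p$ vanishes identically. Hence the rank is constant near $p$, and Cramer's rule gives a rational basis for the kernel. To obtain (1), apply this first to $R_q^T$ and then to the matrix formed by stacking the stress matrices of a basis of stresses.

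Since the rank of $R_q$ is constant, its Moore--Penrose inverse $R_q^+$ is smooth on $U$. For (2) take $u(q)=u_0+R_q^+(b(q)-R_q(u_0))$.
\end{proof}

The implication $(1)\Rightarrow(2)$ in Theorem \ref{main} is Hendrickson's condition. His condition also shows that $G$ is $(d+1)$-connected, so the next lemma supplies the purely combinatorial parts of the theorem.

\begin{lem}\label{conn}
Let $G'$ be a vertex split or a spider split of a $(d+1)$-connected graph $G$. Then conditions $(2)$ and $(3)$ of Theorem \ref{main} are equivalent. For a vertex split they hold if and only if the split is non-trivial.
\end{lem}

\begin{proof}
Assume (2). For a spider split $|C|=d$, so $G'-C$ is connected. For a vertex split $G'-C$ is $2$-connected, so it stays connected when an edge is deleted. This gives (3).

Assume (3). Then $A_1$ and $A_2$ are non-empty, so $v_1$ and $v_2$ have degree at least $d+1$. Let $S$ be a set of at most $d$ vertices of $G'$. We check that $G'-S$ is connected.

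If $S$ contains $v_1$ and $v_2$, then $G'-S$ is $G$ with fewer than $d$ vertices deleted. If $S$ contains just one of them, say $v_1$, then $G'-S-v_2$ is $G$ with at most $d$ vertices deleted, and $v_2$ has a neighbour in it. If $S$ contains neither, then each component of $G'-S$ contains $v_1$ or $v_2$, because $G-S$ is connected. These two vertices are adjacent or have a common neighbour outside $S$, unless the move is a spider split and $S=C$. That case is covered by (3).

Finally, for a vertex split the graph $G-(C\cup\{v\})$ is connected. So (3) holds exactly when $A_1$ and $A_2$ are non-empty.
\end{proof}

For spider splits a degree condition is not enough. Let $G$ consist of two copies of $K_{d+2}$ sharing the $d+1$ vertices of $C\cup\{v\}$, and put one of the two remaining vertices in each $A_i$. Then $C$ separates $G'$.

\section{Splitting Theory}
\label{theory}

We first bound the effect of a split on $k$. The limiting position used here is the one from Whiteley's proof that splitting preserves rigidity \cite{Whi90}.

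\begin{lem}\label{limit}
Suppose the generic frameworks of $G$ are infinitesimally rigid, and let $G'$ be a vertex split or a spider split of $G$. Then $k(G')\leq k(G)+1$.
\end{lem}

\begin{proof}
Let $(G,p)$ be generic, and let $p'$ be the placement of $G'$ obtained by putting $v_1$ and $v_2$ at $p_v$. For a spider split the vectors $p_v-p_c$, $c\in C$, form a basis of $\bR^d$, and we let $R'$ be the rigidity matrix of $(G',p')$. For a vertex split we complete these vectors to a basis with a vector $t$. We define $R'$ in the same way, except that the zero row of $v_1v_2$ is replaced by the functional $u\mapsto t\cdot(u_{v_1}-u_{v_2})$. For a spider split, ignore all references below to $t$ and to the edge $v_1v_2$.

Suppose $R'u=0$. Comparing the rows of $v_1c$ and $v_2c$ shows that $u_{v_1}-u_{v_2}$ is orthogonal to each $p_v-p_c$. It is also orthogonal to $t$, so $u_{v_1}=u_{v_2}$. Thus $\ker R'$ is identified with $\ker R_p$, and
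\begin{equation}\label{fullrank}
\rank R'=d(n+1)-\tbinom{d+1}{2}.
\end{equation}

Next, every stress $\omega$ of $(G,p)$ lifts to a row dependence $\omega'$ of $R'$. Put
\[ \omega'_{v_1c}=\lambda_c,\qquad \omega'_{v_2c}=\omega_{vc}-\lambda_c\quad(c\in C),\qquad \omega'_{v_1v_2}=\lambda, \]
and give each other edge the value of the corresponding edge of $G$. The equations at the vertices other than $v_1,v_2$ hold, and so does the sum of the equations at $v_1$ and $v_2$. The equation at $v_1$ is
\begin{equation}\label{lift}
\sum_{j\in A_1}\omega_{vj}(p_v-p_j)+\sum_{c\in C}\lambda_c(p_v-p_c)+\lambda t=0,
\end{equation}
and it can be solved for the $\lambda_c$ and $\lambda$. Identify $\bR^V$ with the functions on $V(G')$ that agree at $v_1$ and $v_2$. For $x,y\in\bR^V$ we then have $\omega'\cdot(x*y)=\omega\cdot(x*y)$, the products being taken in $G'$ and $G$ respectively.

Choose generic placements $q(m)$ of $G'$ with $q(m)\to p'$ and
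\[ m\big(q(m)_{v_1}-q(m)_{v_2}\big)\to t \]
as $m\to\infty$. Let $R_m$ be the rigidity matrix of $(G',q(m))$ with the row of $v_1v_2$ multiplied by $m$. Then $R_m\to R'$. The rank in \eqref{fullrank} is the largest possible, so $\rank R_m=\rank R'$ for large $m$. Hence each $\omega'$ is a limit of row dependences $\omega_m$ of $R_m$.

Choose subspaces $Z_m\subseteq K(q(m))\cap\bR^V$ of dimension $k(G')-1$. After passing to a subsequence, they converge to a subspace $Z\subseteq\bR^V$ of the same dimension. Let $x\in Z$ be the limit of vectors $x_m\in Z_m$, and let $y\in\bR^V$. The vector $\omega_m$ agrees with a stress of $(G',q(m))$ except on $v_1v_2$, where $x_m*y$ vanishes. So $\omega_m\cdot(x_m*y)=0$, and in the limit $\omega\cdot(x*y)=0$. Since $\omega$ and $y$ were arbitrary, $Z\subseteq K(p)$.
\end{proof}

The next three lemmas analyse the case $k(G)=d+2$. The first is an infinitesimal version of a fact from \cite{GHT}: the squared edge lengths of the placements with coordinates in $K(p)$ fill out a full-dimensional subset of a linear space. Garamv\"olgyi \cite{Gar} develops this viewpoint further. We give a direct proof.

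\begin{lem}\label{flat}
Let $U$ be as in Lemma \ref{smooth} and let $q\in U$. If $R_q(u)\in L(q)$ then $u^1,\dots,u^d\in K(q)$. Consequently $R_q$ induces an injective linear map
\[ \big(\bR^V/K(q)\big)^d\longrightarrow \bR^E/L(q). \]
\end{lem}

\begin{proof}
Write $R_q(u)=\sum_\mu x_\mu*y_\mu$ with $x_\mu,y_\mu\in K(q)$. Fix $h\in(\bR^V)^d$. By Lemma \ref{smooth}(1) we can extend $x_\mu,y_\mu$ to smooth curves $x_\mu(s),y_\mu(s)\in K(q+sh)$, for small $s$. Their products lie in $I(q+sh)$. So by Lemma \ref{smooth}(2) we can extend $u$ to a smooth curve with
\[ R_{q+sh}(u(s))=\sum_\mu x_\mu(s)*y_\mu(s). \]
Differentiating at $s=0$ gives
\[ \sum_a h^a*u^a=\sum_\mu(\dot x_\mu*y_\mu+x_\mu*\dot y_\mu)-R_q(\dot u). \]
Every term on the right lies in $I(q)$. Since $h$ is arbitrary, \eqref{kernel} shows that each $u^a$ is in $K(q)$.

Conversely $R_q$ maps $K(q)^d$ into $L(q)$, because each $q^a$ is in $K(q)$. The induced map is therefore well defined and injective.
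\end{proof}

\begin{lem}\label{factor}
Let $G$ be connected with $n\geq d+3$ and $k(G)=d+2$, and let $p$ be generic. Then there are non-constant $f,g\in\bR^V$ such that $f*g=0$ and $f+g$ is a non-zero linear combination of $p^1,\dots,p^d$.
\end{lem}

\begin{proof}
After shrinking $U$, we may choose a smooth $z=z(q)$ such that $\one,q^1,\dots,q^d,z$ is a basis of $K(q)$ for all $q\in U$. Since $z*z\in L(q)\subseteq I(q)$, there is a smooth $u=u(q)$ with $z*z=R_q(u)$. By Lemma \ref{flat} each $u^a$ lies in $K(q)$. Expanding the $u^a$ in our basis gives
\[ z*z=2\sum_a\beta_a\,q^a*z+\sum_{a,b}\gamma_{ab}\,q^a*q^b, \]
with coefficients depending smoothly on $q$. We complete the square by replacing $z$ with $z-\sum_a\beta_aq^a$. This keeps the basis property and yields
\begin{equation}\label{conic}
z*z=\sum_{a,b}M_{ab}\,q^a*q^b\qquad(q\in U),
\end{equation}
where $M=M(q)$ is a smooth symmetric $d\times d$ matrix.

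Differentiate \eqref{conic} at $p$ in a direction $h\in(\bR^V)^d$. From now on $z$ and $M$ denote their values at $p$. We obtain
\[ 2\,z*\dot z=2\sum_{a,b}M_{ab}\,p^a*h^b+\sum_{a,b}\dot M_{ab}\,p^a*p^b. \]
The last sum lies in $L(p)$. Writing $(Mh)^a=\sum_bM_{ab}h^b$, we conclude that
\begin{equation}\label{incl}
R_p(Mh)\in z*\bR^V+L(p)\qquad\text{for every }h.
\end{equation}

Put $r=\dim\bR^V/K(p)=n-d-2\geq1$. As $h$ varies, the classes of $Mh$ fill a subspace of $(\bR^V/K(p))^d$ of dimension $r\cdot\rank M$. By Lemma \ref{flat}, the classes of $R_p(Mh)$ fill a subspace of $\bR^E/L(p)$ of the same dimension. On the other hand $z*K(p)\subseteq L(p)$, so the image of $z*\bR^V$ in $\bR^E/L(p)$ has dimension at most $r$. Hence \eqref{incl} gives $\rank M\leq1$.

Equation \eqref{conic} now reads $z*z=\pm\, y*y$ for some $y$ in the span of $p^1,\dots,p^d$. As $G$ is connected and $z$ is not constant, $z*z$ has a positive entry. So the sign is positive and $y\neq0$. Take $f=y+z$ and $g=y-z$. Then $f*g=0$ and $f+g=2y$. Neither $f$ nor $g$ is constant, since $z$ is not in the span of $\one,p^1,\dots,p^d$.
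\end{proof}

The equation $f*g=0$ says that every edge lies inside a level set of $f$ or a level set of $g$. Genericity limits the way these level sets can overlap.

\begin{lem}\label{cut}
Let $G$ be connected, let $p$ be generic, and let $f,g$ satisfy the conclusion of Lemma \ref{factor}. Then $G$ has a separating set of at most $d$ vertices.
\end{lem}

\begin{proof}
Form a bipartite multigraph $H$ whose two colour classes are the level sets of $f$ and the level sets of $g$. For each $i\in V$ it has one edge $e_i$, joining the two level sets that contain $i$. If $ij\in E$ then $e_i$ and $e_j$ share an end. It follows that $H$ is connected. Let $H$ have $N$ vertices and let $T$ be a spanning tree of $H$. There are $c=n-N+1$ edges of $H$ outside $T$.

We claim that $c\leq d-1$. Let $W\subseteq\bR^V$ be spanned by the indicator vectors of the $N$ level sets. The indicators in each colour class sum to $\one$, so $W$ has codimension at least $c$. If $c\geq d$, there is a surjective linear map $\pi:\bR^V\to\bR^d$ with rational entries which vanishes on $W$. Then $\det(\pi q^1,\dots,\pi q^d)$ is a non-zero polynomial in $q$ with rational coefficients, so it does not vanish at $p$. But $f+g$ is a non-zero combination of the $p^a$ lying in $W$. This contradiction proves the claim.

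Since $f$ and $g$ are not constant, both colour classes have at least two members. So $T$ is not a star, and it has an edge $e_w$ such that both components of $T-e_w$ contain an edge. Let
\[ S=\{w\}\cup\{i\in V: e_i\notin E(T)\}. \]
Then $|S|=c+1\leq d$. The two components of $T-e_w$ divide $V\setminus S$ into two non-empty sets. No edge of $G$ joins these sets, because edges in different components have no common end.
\end{proof}

One more lemma is needed for Theorem \ref{forces}. Sliding vertices along lines through a fixed vertex is a familiar device for cone graphs \cite{CW}, \cite{CGT}. When the stress has maximum rank it can be used at any vertex, and it lets us prescribe the magnitudes of the forces there. Fix $v\in V$, and let $D(q)$ be the space of vectors $\alpha\in\bR^{V\setminus\{v\}}$ which are supported on $N(v)$ and satisfy $\sum_j\alpha_j(q_j-q_v)=0$.

\begin{lem}\label{slide}
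Suppose $q$ affinely spans $\bR^d$ and $(G,q)$ has a stress $\omega$ whose matrix has rank $n-d-1$. Let $U$ be a neighbourhood of $q$. Then for every $\alpha\in D(q)$ close enough to $(\omega_{vj})_j$, some placement in $U$ has a stress whose forces at $v$ are $\alpha_j(q_j-q_v)$, $j\in N(v)$.
\end{lem}

\begin{proof}
Here $\omega_{vj}=0$ for $j\notin N(v)$. Translate so that $q_v=0$, and let $\Omega_0$ be $\Omega$ with row and column $v$ deleted. The columns of $\Omega$ sum to zero, so $\ker\Omega_0$ is identified with $\{x\in\ker\Omega:x_v=0\}$. By the rank hypothesis this space is spanned by $q^1,\dots,q^d$. As $\Omega_0$ is symmetric, its image contains $D(q)$. Also $\Omega_0\one=(\omega_{vj})_j$. So we can solve $\Omega_0\tau=\alpha$ with $\tau$ close to $\one$. For $i,j\neq v$ set
\[ \tilde q_v=0,\qquad \tilde q_j=q_j/\tau_j,\qquad \tilde\omega_{ij}=\tau_i\tau_j\omega_{ij},\qquad \tilde\omega_{vj}=\tau_j\alpha_j. \]
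Then $\tilde q\in U$ and $\tilde\omega$ is supported on $E$.

Let $\Delta$ be the diagonal matrix with entries $\tau_j$. The matrix $\Delta\Omega_0\Delta$ has off-diagonal entries $-\tilde\omega_{ij}$ and row sums $\tilde\omega_{vj}$. It is therefore the matrix of $\tilde\omega$ with row and column $v$ deleted. It annihilates the coordinate functions of $\tilde q$, so $\tilde\omega$ is in equilibrium at every vertex other than $v$, and hence at $v$ too. The forces at $v$ are $\tilde\omega_{vj}\tilde q_j=\alpha_jq_j$.
\end{proof}

The three theorems now follow.

\begin{proof}[Proof of Theorem \ref{gap}]
Theorem \ref{ght} gives $(1)\Rightarrow(2)$.

Assume (2). The rigidity matrix has constant rank near $p$, so the space of stresses varies continuously there. Hence nearby generic placements also have a stress matrix of rank at least $n-d-2$. This gives (3).

Assume (3). If $n=d+2$ then $G$ is complete, and so globally rigid. If $n\geq d+3$ then Lemmas \ref{factor} and \ref{cut} exclude $k(G)=d+2$. Since $K(p)$ contains $\one,p^1,\dots,p^d$, we have $k(G)=d+1$, and (1) follows from Theorem \ref{ght}.
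\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Section \ref{stresses}, only $(2)\Rightarrow(1)$ remains. Theorem \ref{ght} gives $k(G)=d+1$, so $k(G')\leq d+2$ by Lemma \ref{limit}. Now apply Theorem \ref{gap} to $G'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{forces}]
(1) Let $P$ be such a polynomial and take $U$ from Lemma \ref{smooth}. By Theorem \ref{ght} and continuity we may assume that every $q\in U$ affinely spans $\bR^d$ and has a stress matrix of rank $n-d-1$. Write a general stress in the rational basis and substitute its forces into $P$. The coefficients of the resulting polynomial are rational functions of $q$ over $\bQ$. They vanish at $p$, so they vanish identically. Thus $P$ vanishes on the forces at $v$ of every stress of every placement in $U$.

By Lemma \ref{slide}, for each $q\in U$ the equation
\begin{equation}\label{vanish}
P\big((\alpha_j(q_j-q_v))_{j\in N(v)}\big)=0
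\end{equation}
holds for all $\alpha$ in a non-empty open subset of $D(q)$, and therefore for all $\alpha\in D(q)$. Since $v$ has degree at least $d+1$ and $p$ is generic, some $\alpha\in D(p)$ is non-zero throughout $N(v)$. Let $(f_j)$ be any system with sum zero which is close to $(\alpha_j(p_j-p_v))$. Put $q_j=p_v+f_j/\alpha_j$ for $j\in N(v)$, and $q_i=p_i$ for all other $i$. Then $q\in U$ and $\alpha\in D(q)$, so $P((f_j))=0$ by \eqref{vanish}. Hence $P$ vanishes on an open subset of the space $\sum_jf_j=0$, and so on all of it.

(2) For a fixed vertex and partition, the determinant of the $d$ partial sums does not vanish identically on the space $\sum_jf_j=0$, because $X_0$ is non-empty. By (1) it is a non-zero polynomial on the space of stresses of $(G,p)$. By Theorem \ref{ght}, so is some minor of $\Omega$ of order $n-d-1$. Choose a stress at which none of these finitely many polynomials vanishes.

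(3) Apply (2) with $X_0=A_2$ and $X_d=A_1$, taking the singletons of $C$ as the other parts. For this stress, the first sum in \eqref{lift} is not in the span of the vectors $p_v-p_c$. So $\lambda\neq0$, and the row of $v_1v_2$ in $R'$ is a combination of the other rows. Deleting it leaves the rigidity matrix of $(G'-v_1v_2,p')$, which therefore has the rank given in \eqref{fullrank}.
\end{proof}

\section{Further Work}
\label{further}

By Theorem \ref{main}, any graph reached from $K_{d+2}$ by edge additions, vertex splits and spider splits, through $(d+1)$-connected graphs only, is globally rigid in $\bR^d$. We do not claim that every globally rigid graph arises in this way. Finding natural classes in which a reverse split is always available is now a purely combinatorial problem. The triangle sequences of Nixon and Owen \cite{NO} may be useful for it.

Some condition on the intermediate graphs is needed. Let $d=2$ and join a triangle $xyz$ to three vertices $a,b,c$ of $K_4$ by the edges $xa$, $yb$, $zc$. Contracting $xy$, then contracting the merged vertex into $a$, and then contracting $za$ reverses three vertex splits and returns $K_4$. The graph is $3$-connected, but it is not globally rigid because deleting $xa$ makes it flexible. We do not know whether two splits can produce such an example in some dimension. This would be impossible if every $(d+1)$-connected graph with $k(G)=d+3$ had exactly $d+3$ vertices, as the octahedron and its cones do.

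Lastly, one can ask for an analogue of Theorem \ref{gap} for frameworks supported on a hypersurface in $\bR^d$. Lemma \ref{flat} depends on the bilinearity of the product $*$, so the curvature of the hypersurface would have to be taken into account.

\begin{thebibliography}{99}

\bibitem{AR} L. Asimow and B. Roth, The rigidity of graphs, Trans. Amer. Math. Soc. 245 (1978), 279--289.

\bibitem{ChW} M. Cheung and W. Whiteley, Transfer of global rigidity results among dimensions: graph powers and coning, preprint, York University, 2005.

\bibitem{Con91} R. Connelly, On generic global rigidity, in Applied Geometry and Discrete Mathematics, DIMACS Ser. Discrete Math. Theoret. Comput. Sci. 4, Amer. Math. Soc., 1991, 147--155.

\bibitem{Con05} R. Connelly, Generic global rigidity, Discrete Comput. Geom. 33 (2005), 549--563.

\bibitem{Con09} R. Connelly, Questions, conjectures and remarks on globally rigid tensegrities, manuscript, 2009.

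\bibitem{CGT} R. Connelly, S. J. Gortler and L. Theran, Affine rigidity and conics at infinity, Int. Math. Res. Not. (2018), 4084--4102.

\bibitem{CW} R. Connelly and W. Whiteley, Global rigidity: the effect of coning, Discrete Comput. Geom. 43 (2010), 717--735.

\bibitem{CJT1} J. Cruickshank, B. Jackson and S. Tanigawa, Vertex splitting, coincident realisations, and global rigidity of braced triangulations, Discrete Comput. Geom. 69 (2023), 192--208.

\bibitem{CJT2} J. Cruickshank, B. Jackson and S. Tanigawa, Global rigidity of triangulated manifolds, Adv. Math. 458 (2024).

\bibitem{Gar} D. Garamv\"olgyi, Stress-linked pairs of vertices and the generic stress matrix, preprint, 2023.

\bibitem{GHT} S. J. Gortler, A. D. Healy and D. P. Thurston, Characterizing generic global rigidity, Amer. J. Math. 132 (2010), 897--939.

\bibitem{Hen} B. Hendrickson, Conditions for unique graph realizations, SIAM J. Comput. 21 (1992), 65--84.

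\bibitem{JJ} B. Jackson and T. Jord\'an, Connected rigidity matroids and unique realizations of graphs, J. Combin. Theory Ser. B 94 (2005), 1--29.

\bibitem{JS} T. Jord\'an and Z. Szabadka, Operations preserving the global rigidity of graphs and frameworks in the plane, Comput. Geom. 42 (2009), 511--521.

\bibitem{JT} T. Jord\'an and S. Tanigawa, Global rigidity of triangulations with braces, J. Combin. Theory Ser. B 136 (2019), 249--288.

\bibitem{NO} A. Nixon and J. C. Owen, An inductive construction of $(2,1)$-tight graphs, Contrib. Discrete Math. 9 (2014).

\bibitem{NR} A. Nixon and E. Ross, One brick at a time: a survey of inductive constructions in rigidity theory, in Rigidity and Symmetry, Fields Inst. Commun. 70, Springer, 2014, 303--324.

\bibitem{Whi90} W. Whiteley, Vertex splitting in isostatic frameworks, Structural Topology 16 (1990), 23--30.

\bibitem{Whi96} W. Whiteley, Some matroids from discrete applied geometry, in Matroid Theory, Contemp. Math. 197, Amer. Math. Soc., 1996, 171--311.

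\end{thebibliography}

\end{document}
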